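\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PPAD}{\ensuremath{\mathsf{PPAD}}}
\newcommand{\FIXPA}{\ensuremath{\mathsf{FIXP}_a}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\coNP}{\ensuremath{\mathsf{coNP}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kA}{\mathrm{A}}
\newcommand{\kS}{\mathrm{S}}
\newcommand{\pa}{\mathrm{par}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Dn}{\mathrm{Dn}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{The complexity of computing a perfect or proper equilibrium for almost every extensive form game,\\ and the value of every stochastic game}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Refinements of Nash equilibrium are defined by letting trembles vanish, and the value of an undiscounted stochastic game is obtained by letting the discount rate vanish. Approximating either limit can require a doubly exponentially small parameter. We show that such a parameter can be handled within \PPAD.

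For extensive form games of perfect recall with three or more players, approximating a sequential, perfect, quasi-perfect or proper equilibrium is known to be \FIXPA-complete. We show that, for every game tree and all but an exponentially small fraction of payoffs, each of these problems is in \PPAD. This includes normal form proper equilibrium, and it includes behavior off the equilibrium path. The smoothed problems are \PPAD-complete. The result rests on a notion of ``almost'' refinement that is \PPAD-complete for all games.

For stochastic games our result holds in the worst case. Approximating the undiscounted value of a zero-sum stochastic game, and in particular of a concurrent reachability game, is in \PPAD. The associated gap problem is therefore in $\NP\cap\coNP$.
\end{abstract}

\section{Introduction}

A Nash equilibrium of an extensive form game of perfect recall (EFGPR) may prescribe unreasonable play at information sets that it does not reach. The standard remedies, among them sequential, perfect, quasi-perfect and proper equilibrium, let the players make mistakes with probability at most $\epsilon$ and then take $\epsilon\to0$. Etessami \cite{E14} showed that approximating a sequential, perfect or quasi-perfect equilibrium of an $n$-player EFGPR is \FIXPA-complete. His reduction replaces the limit by the single value $\epsilon=2^{-2^{\poly}}$, which an algebraic circuit produces by repeated squaring.

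This bound does not lead to a path following algorithm on numbers of polynomial length. The class \FIXPA\ is hard for basic problems of exact arithmetic, and it is not known to lie in the polynomial hierarchy \cite{EY10}. Etessami therefore also defined $\delta$-almost $\epsilon$-perfect equilibria, which can be computed in \PPAD\ when $\epsilon$ is written in binary. But such an $\epsilon$ is far too large for his proximity theorem to apply. So one result locates a true refinement, and the other is in \PPAD. It is natural to ask when both can be had at once. We show that they can for almost every game.

The same obstacle arises for stochastic games. Their undiscounted value is the limit of the discounted values, and the discount rate that approximates it can be doubly exponentially small. There our method removes the obstacle for every game.

\medskip\noindent{\bf Related work.}
The \FIXPA\ bound was proved for perfect equilibria of normal form games in \cite{EHMS14}. After \cite{E14}, Hansen and Lund extended it to proper equilibria of normal form games \cite{HL18} and to quasi-proper equilibria \cite{HL21}. Zhang, Anagnostides, Fragkia, Balcan and Sandholm \cite{Z26} recently extended it to normal form proper equilibria of EFGPRs. They reduce properness to a condition on sequences, which we also use (see also \cite{HCD26}). The \PPAD\ bounds for exact refinements in these papers concern two-player or polymatrix games. Etessami asked what the right ``almost'' relaxation of properness is, and whether it is in \PPAD. The authors of \cite{Z26} remark that the usual relaxation does not carry over to notions defined as limits.

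Kreps and Wilson \cite{KW82} characterized sequential equilibria by perturbing both strategies and payoffs. Blume and Zame \cite{BZ94} used semi-algebraic geometry to show that sequential and perfect equilibria coincide for generic payoffs. Section~\ref{sec:near} is a quantitative argument in that spirit, using a volume estimate of a kind familiar from the study of condition numbers \cite{BCL08}. One of our two fixed point maps is the agent logit response of McKelvey and Palfrey \cite{MP98}, which Turocy \cite{T10} traces numerically in logarithmic coordinates. Our treatment of widely separated scales is related to layered least squares \cite{VY96}.

For zero-sum stochastic games, approximating the \emph{discounted} value is in \PPAD\ when the discount rate is written in binary \cite{EY10}. For the undiscounted value, the general algorithms take exponential time \cite{HKLMT11,OB21}, and near-optimal strategies may need doubly exponentially small probabilities \cite{HKM09}. An $\NP\cap\coNP$ bound for concurrent reachability games was claimed in \cite{CMJ04}, but the proof was flawed (see \cite{EY08,FM13}). Frederiksen and Miltersen \cite{FM13} wrote strategies in floating point and obtained the bound $\mathsf{TFNP}[\NP]$, at the second level of the polynomial hierarchy. This was extended to more general objectives in \cite{ACSS24}, and it is the best previous bound that we know of. Solan \cite{S03} showed that the value is insensitive to small \emph{relative} changes of the transition probabilities. We do not use his theorem, but that phenomenon underlies Section~\ref{sec:stoch}.

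\medskip\noindent{\bf Our results.}
The number of players is part of the input, and all precision parameters are given in binary.
\begin{enumerate}
\item Call an assessment \emph{$\rho$-almost proper} if, for \emph{every} $\epsilon>0$, it is within $\rho$ of an $\epsilon$-proper equilibrium of some game whose payoffs are within $\rho$ of the given ones. Computing one is \PPAD-complete, both for extensive form and for normal form properness (Theorem~\ref{thm:almost}).

\item For every game tree, and all but an exponentially small fraction of payoffs, every $\rho$-almost proper assessment is $\delta$-close to an exact one. Here $\log(1/\rho)$ need only be polynomial in the size of the tree and $\log(1/\delta)$ (Theorem~\ref{thm:near}). Thus approximating a sequential, perfect, quasi-perfect, quasi-proper, extensive form proper or normal form proper equilibrium is in \PPAD\ for almost every game (Corollary~\ref{cor:smooth}).

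\item Computing a stationary $\delta$-equilibrium of an $n$-player discounted stochastic game is in \PPAD\ even when the discount rate is $2^{-E}$ with $E$ written in binary (Theorem~\ref{thm:disc}). Hence approximating the undiscounted value of a zero-sum stochastic game is in \PPAD\ (Theorem~\ref{thm:value}).
\end{enumerate}
Exceptional payoffs in (2) cannot be avoided unless $\FIXPA=\PPAD$.

\medskip\noindent{\bf Outline of proof ideas.}
The logarithm of $2^{-2^{\poly}}$ has polynomially many bits. We therefore look for fixed points in logarithmic coordinates, where conditional payoffs are Lipschitz functions. An approximate fixed point then satisfies the equilibrium conditions only up to small errors, and these errors are vastly larger than $\epsilon$. The main task is to show that they do no harm.

For EFGPRs we show that the errors can be absorbed \emph{exactly} by a small change of the payoffs. Normal form properness is the hard case. It compares the costs of mistakes at different information sets, and those costs can differ in size by doubly exponential factors. We compress the large gaps between scales, respond to the compressed costs, and undo the compression by a sensitivity theorem for linear inequalities. A volume argument then shows that a small change of payoffs rarely matters.

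For stochastic games we encode a value vector by the order of the states and, essentially, the logarithms of the gaps between consecutive values. At an approximate fixed point, the expected rise and the expected fall of the value agree up to a factor close to $1$. Rescaling the gaps geometrically turns this into exact martingale inequalities.

\section{Definitions and Background}

All norms are $\ell_\infty$. A search problem is in \PPAD\ if it reduces in polynomial time to \textsc{End-of-Line}, so that every solution of the latter instance yields a correct output.

\medskip\noindent{\bf Extensive form games.}
We write an EFGPR as $G=(T,u)$. The \emph{tree} $T$ has $N\ge2$ nodes and $n\le N$ players, and it includes the information sets and the positive rational chance probabilities. The vector $u\in\R^m$, $m\le N^2$, lists each player's payoff at each leaf. Input games are scaled so that $u\in[0,1]^m$. We write $U_i$ for player $i$'s expected payoff.

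A \emph{sequence} of player $i$ is either $\emptyset$ or a pair $ha$, where $h$ is an information set of $i$ and $a$ is an action at $h$. Each player has at most $N$ sequences. By perfect recall, all nodes of $h$ are preceded by the same moves of $i$. The last of these is $\pa(h)$, which is $\emptyset$ if there is none. We write $e\preceq\sigma$ if the nonempty sequence $e$ is $\sigma$ or one of the player's moves preceding $\sigma$. A pure strategy \emph{plays} $\sigma$ if it makes every move $e\preceq\sigma$.

Let $b$ be a fully mixed behavior profile. We use the following quantities.
\begin{itemize}
\item The \emph{realization weight} of $\sigma$ is $x_b(\sigma)=\prod_{e\preceq\sigma}b(e)$.
\item The \emph{reach} $\omega_b(h)\in(0,1]$ is the probability of reaching $h$ when its owner plays $\pa(h)$ and everyone else follows $b$.
\item The \emph{assessment} $y(b)\in[0,1]^d$, $d\le2N$, consists of $b$ and the conditional probability of each decision node given its information set.
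\item $q^{\kA}_b(ha)$ is the owner's expected payoff, conditional on reaching $h$, when he chooses $a$ and then follows $b$. The quantity $q^{\kS}_b(ha)$ is the same, except that he continues optimally after $a$.
\item For $\kappa\in\{\kA,\kS\}$, the \emph{regret} is $t^\kappa_b(ha)=\max_{a'}q^\kappa_b(ha')-q^\kappa_b(ha)$.
\end{itemize}

Fix a player $i$. Let $g(\sigma)$ be the sum of $i$'s payoffs at the leaves where his last move is $\sigma$, each weighted by the probability that chance and the other players play to that leaf. Define
\begin{equation}\label{eq:v}
v(\sigma)=g(\sigma)+\sum_{h:\,\pa(h)=\sigma}v(h),\qquad v(h)=\max_a v(ha).
\end{equation}
Then $v(ha)=\omega_b(h)q_b^{\kS}(ha)$. Summing $g$ over the sequences played by a pure strategy $s$, and telescoping, gives
\begin{equation}\label{eq:loss}
U_i(s,b_{-i})=v(\emptyset)-\sum_{ha\text{ played by }s}\omega_b(h)\,t^{\kS}_b(ha).
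\end{equation}
The \emph{loss} of $s$ is the amount by which its payoff falls short of a best response. The \emph{cost} $c_b(\sigma)$ is the least loss of a pure strategy that plays $\sigma$. Every information set has an action of regret $0$, so $c_b(\sigma)=\sum_{ha\preceq\sigma}\omega_b(h)t_b^{\kS}(ha)$.

\medskip\noindent{\bf Equilibrium.}
A fully mixed profile $b$ is \emph{$\epsilon$-proper of kind $\kA$} (for ``agent'') if, at every information set,
\[
t^{\kA}_b(ha)>t^{\kA}_b(ha')\ \Longrightarrow\ b(ha)\le\epsilon\, b(ha').
\]
It is \emph{$\epsilon$-proper of kind $\kS$} (for ``sequence'') if, for any two sequences of the same player,
\[
c_b(\sigma)>c_b(\sigma')\ \Longrightarrow\ x_b(\sigma)\le\epsilon\, x_b(\sigma').
\]
Both conditions become stronger as $\epsilon$ decreases. A \emph{proper assessment of kind $\kappa$} is a limit point, as $\epsilon\to0$, of assessments of $\epsilon$-proper profiles of that kind.

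These two kinds cover all the refinements that we have mentioned. The last assertion of the next proposition is due in substance to \cite{Z26}. We include a proof of the form that we need.

\begin{proposition}\label{prop:refine}
A proper assessment of either kind is a sequential equilibrium. For kind $\kA$, its behavior profile is extensive form proper, and hence perfect. For kind $\kS$, its behavior profile is quasi-proper, and hence quasi-perfect, and it is realization equivalent to a proper equilibrium of the normal form.
\end{proposition}

\begin{proof}
Kind $\kA$ is Myerson's condition \cite{M78} for the agent normal form. For kind $\kS$, if $q_b^{\kS}(ha)<q_b^{\kS}(ha')$ then $c_b(ha)>c_b(ha')$, so $b(ha)\le\epsilon b(ha')$. This is the definition of $\epsilon$-quasi-properness. The limit assessments are sequential by \cite{KW82,vD84}; see \cite[Proposition 3]{E14}.

For the last assertion, fix $0<\epsilon<1/2$ and a player with pure strategy set $S$. Let $b$ be $\hat\epsilon$-proper of kind $\kS$, where $\hat\epsilon\le\min\{1/(2N),\ \epsilon^{|S|}/(2|S|)\}$. It suffices to find a fully mixed $\mu\in\Delta(S)$ with realization weights $x=x_b$, such that $\mu(s)\le2\epsilon\mu(s')$ whenever $s$ has greater loss than $s'$.

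Let $0=\ell_0<\ell_1<\cdots$ be the distinct losses, and let $m_j=\min\{x(\sigma):c_b(\sigma)\le\ell_j\}$. Give a strategy $s$ of loss $\ell_j$ the mass $f(s)=\epsilon^jm_j/(2|S|)$. If $s$ plays $\sigma$, then $f(s)\le x(\sigma)/(2|S|)$. Subtracting the realization weights of $f$ from $x$ therefore leaves a vector $x'$ with $x/2\le x'\le x$. It is $x'(\emptyset)$ times the vector of realization weights of a behavior strategy $b'$.

Call $ha$ a \emph{mistake} if $t^{\kS}_b(ha)>0$. For a mistake, $c_b(ha)>c_b(\pa(h))$, so $b'(ha)\le2\hat\epsilon$. Call a pure strategy \emph{simple} if the mistakes that it plays form a chain under $\preceq$. Then $b'$ is realization equivalent to a mixture $\pi$ of simple strategies. To see this, work upwards through the player's information sets. Suppose that we have such mixtures for the continuations at all $h$ with $\pa(h)=\sigma$. Their probabilities of playing some mistake sum to at most $2N\hat\epsilon\le1$. So they can be coupled in such a way that at most one of them plays a mistake, and the combined continuation is simple. Prefixing one move to a simple continuation keeps it simple.

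Put $\mu=f+x'(\emptyset)\pi$. Let $s$ and $s'$ have losses $\ell_j>\ell_{j'}$. Then $f(s)\le\epsilon f(s')$. If $\pi(s)>0$, then $s$ plays a sequence $\sigma$ of cost $\ell_j$, namely its last mistake. Hence $x'(\emptyset)\pi(s)\le x(\sigma)\le\hat\epsilon m_{j'}\le\epsilon f(s')$. Thus $\mu(s)\le2\epsilon\mu(s')$.
\end{proof}

\noindent{\bf Three standard tools.}

\begin{proposition}[{\cite[Proposition 2.2]{EY10}}]\label{prop:ppad}
Suppose that each instance $I$ specifies, in polynomial time, a rational box, and that $F$ maps the box to itself with Lipschitz constant $2^{\poly(|I|)}$. Suppose that $F$ can be evaluated at rational points to any given number of bits in polynomial time. Then, given $I$ and a rational $\rho>0$, finding a rational $z$ with $\|F(z)-z\|\le\rho$ is in \PPAD.
\end{proposition}

The statement in \cite{EY10} assumes exact evaluation. To obtain the form above, apply it to the piecewise linear interpolation of approximate values of $F$ on an exponentially fine Kuhn triangulation.

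\begin{proposition}[{\cite[Chapters 7 and 14]{BPR06}}]\label{prop:rag}\mbox{}
\begin{enumerate}
\item There is a polynomial $P$ with the following property. Let $\Psi(\epsilon)$ be an existential formula over the reals, with one free variable and rational coefficients, whose length and degrees are at most $\ell$. Then its truth value is constant on $(0,2^{-2^{P(\ell)}}]$.
\item A subset of $\R^k$ defined by a Boolean combination of sign conditions on $s$ real polynomials of degree at most $D$ has at most $(O(sD))^k$ connected components.
\end{enumerate}
\end{proposition}

Part (1) follows from quantifier elimination, which yields univariate integer polynomials of degree and bit size $2^{\poly(\ell)}$, together with Cauchy's bound on their nonzero roots. The bound in part (2) does not depend on the coefficients.

Both parts apply to our notions. The assertion ``$b$ is $\epsilon$-proper of kind $\kappa$ in $(T,u)$, and $y=y(b)$'' is an existential formula in $u,b,y,\epsilon$ of length polynomial in the encoding size of $T$. It has $O(N^2)$ variables and $N^{O(1)}$ polynomials of degree at most $N+1$. For kind $\kA$ we compare the owner's expected payoffs after switching to $a$ or to $a'$. For kind $\kS$ we introduce the quantities in (\ref{eq:v}) as variables.

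\begin{proposition}[{\cite[Theorem 5]{CGST86}}]\label{prop:sens}
Let $A$ be a matrix with at most $N$ columns and entries in $\{0,\pm1\}$, and let $H=N^{N+1}$. If $Ar\le\beta$ and the system $Ar'\le\beta'$ is feasible, then it has a solution with $\|r'-r\|\le H\|\beta'-\beta\|$.
\end{proposition}

\section{Computing a $\rho$-almost proper assessment is \PPAD-complete}

A vector $y\in[0,1]^d$ is \emph{$\rho$-almost proper of kind $\kappa$} for $(T,u)$ if the following holds for every $\epsilon>0$:
\begin{equation}\label{eq:almost}
\begin{gathered}
\text{there exist $u'$ and an $\epsilon$-proper profile $b$ of kind $\kappa$ in $(T,u')$}\\
\text{with }\|u'-u\|\le\rho\text{ and }\|y(b)-y\|\le\rho.
\end{gathered}
\end{equation}
The tolerance $\rho$ stays fixed while the trembles vanish.

\begin{theorem}\label{thm:almost}
For either kind, computing a $\rho$-almost proper assessment, given an $n$-player EFGPR and $\rho=2^{-k}$, is \PPAD-complete.
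\end{theorem}

Our output $y$ will have entries that are multiples of $\rho/2$. For any such $y$, the formula (\ref{eq:almost}) has length polynomial in the input. By Proposition~\ref{prop:rag}(1), we can compute an integer $E$, with polynomially many bits and independent of $y$, such that
\begin{equation}\label{eq:E}
\text{if (\ref{eq:almost}) holds for $\epsilon=e^{-E}$, then it holds for every $\epsilon>0$.}
\end{equation}Set
\[
\gamma=\frac{\rho}{6N^2H},\qquad \tau=\frac{\rho\gamma^N}{2N^2},\qquad \Lambda=\frac{E+4N^2}{\tau}.
\]
These numbers also have polynomially many bits.

For a vector $z$ with an entry in $[0,\Lambda]$ for each nonempty sequence, define the profile
\[
b_z(ha)=\frac{e^{-z(ha)}}{\sum_{a'}e^{-z(ha')}}.
\]
For each player, list his information sets as $h_1,h_2,\dots$ in order of nonincreasing reach $\omega=\omega_{b_z}$. Put $\omega(h_0)=w(h_0)=1$, and define the \emph{compressed reach} $w=w_z$ by
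\[
\frac{w(h_j)}{w(h_{j-1})}=\max\Big\{\frac{\omega(h_j)}{\omega(h_{j-1})},\ \gamma\Big\}.
\]
The result does not depend on how ties are ordered, and $\gamma^N\le w(h)\le1$. Our two maps are
\[
F^{\kA}(z)(ha)=\Lambda\, t^{\kA}_{b_z}(ha),\qquad
F^{\kS}(z)(ha)=\Lambda\, w_z(h)\,t^{\kS}_{b_z}(ha).
\]
Regrets lie in $[0,1]$, so both maps send the box to itself.

\begin{lemma}\label{lem:lip}
Both maps satisfy the hypotheses of Proposition~\ref{prop:ppad}. Moreover, $y(b_z)$ can be computed from a rational $z$ to any given number of bits in polynomial time.
\end{lemma}

\begin{proof}
Each $\ln b_z(ha)$ is $2$-Lipschitz in $z$. So the logarithm of a nonzero polynomial in $b_z$ with nonnegative coefficients and degree at most $N$ is $2N$-Lipschitz. This applies to $\omega(h)$. It also applies to the numerator and denominator of each conditional probability of a leaf, including when the owner's continuation is a fixed pure strategy. Hence $q^{\kA}$, and also $q^{\kS}$ as a maximum over such continuations, is $4N$-Lipschitz. The vector $\ln w$ is a continuous piecewise linear function of $\ln\omega$, with Lipschitz constant at most $2N$. Thus both maps are $\Lambda N^{O(1)}$-Lipschitz.

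To evaluate them, store the logarithms of node probabilities. Compute the logarithm of a sum by factoring out its largest term. No subtraction of probabilities is needed, so this gives $\ln\omega$, $w$ and all conditional probabilities to any polynomial precision. Then $q^{\kA}$ and $q^{\kS}$ follow by backward recursion through each player's information sets.
\end{proof}

The next lemma undoes the compression.

\begin{lemma}\label{lem:decompress}
Fix $z$ and a player. Let $K$ be a cone of vectors indexed by his nonempty sequences, defined by homogeneous linear inequalities with coefficients in $\{0,\pm1\}$. Suppose that $\|p\|\le2$ and $(w(h)p(ha))_{ha}\in K$. Then there is $p'$ with $\|p'-p\|\le\rho/(2N)$ and $(\omega(h)p'(ha))_{ha}\in K$.
\end{lemma}

\begin{proof}
We change the weights from $w$ to $\omega$ in at most $N$ steps. At step $j$ we multiply the weights of $h_j,h_{j+1},\dots$ by
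\[
\alpha_j=\frac{\omega(h_j)/\omega(h_{j-1})}{w(h_j)/w(h_{j-1})}\le1.
\]
The weights remain nonincreasing along the list. We maintain a vector $r\in K$. Its \emph{normalized entries} are the $r(ha)$ divided by the current weight of $h$, and initially they equal $p$. We show that each step changes them by at most $3H\gamma$. Since $3NH\gamma=\rho/(2N)\le1$, they stay bounded by $3$, and the lemma follows.

There is nothing to do if $\alpha_j=1$. Otherwise, the current weight $W$ of $h_j$ is at most $\gamma$ times the weight of every earlier information set. Let $J$ be the set of sequences at $h_j,h_{j+1},\dots$, so that $|r(e)|\le3W$ for $e\in J$. The cone $K$ contains a vector that vanishes on $J$, namely $0$. By Proposition~\ref{prop:sens}, it contains such a vector $r^\circ$ with $\|r^\circ-r\|\le3HW$.

Replace $r$ by $\alpha_jr+(1-\alpha_j)r^\circ\in K$. On $J$, entries and weights are both multiplied by $\alpha_j$, so the normalized entries do not change. Outside $J$, they change by at most $3H\gamma$.
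\end{proof}

\begin{lemma}\label{lem:backward}
If $\|F^\kappa(z)-z\|\le1$, then $b_z$ is $e^{-E}$-proper of kind $\kappa$ in some game $(T,u')$ with $\|u'-u\|\le\rho$.
\end{lemma}

\begin{proof}
Write $b=b_z$ and $t=t^\kappa_b$. At each information set some coordinate of $F^\kappa(z)$ is $0$, and all are nonnegative. The denominator in $b_z(ha)$ therefore lies in $[1/e,Ne]$, and
\begin{equation}\label{eq:logb}
|\ln b(ha)+F^\kappa(z)(ha)|\le2+\ln N\le2N.
\end{equation}

We keep $b$ fixed and change each player's payoffs separately. Given numbers $\theta(e)$ for his nonempty sequences, add to his payoff at each leaf the sum of $\theta(e)$ over his moves on the path to that leaf. This changes payoffs by at most $N\|\theta\|$, so it suffices to have $\|\theta\|\le\rho/N$.

We also use the following rounding of a set of at most $N$ nonnegative numbers that contains $0$. Sort the numbers, cut the list at each gap of length at least $\tau$, and replace each number by the least member of its block. This rounding is monotone, fixes $0$, and lowers each number by at most $N\tau$. Numbers with different roundings differ by at least $\tau$.

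\smallskip\noindent\emph{Kind $\kA$.}
At each $h$, round the regrets $t(ha)$ to $\hat t(ha)$, and set
\[
\theta(ha)=(t-\hat t)(ha)-\sum_{a'}b(ha')\,(t-\hat t)(ha').
\]
Then $\|\theta\|\le N\tau\le\rho/N$. Consider the effect on $q^{\kA}_b(ha)$. Later moves of the player contribute $0$ in expectation, because $\theta$ has mean $0$ at each information set. Earlier moves contribute an amount that does not depend on $a$. Hence the new regrets are exactly $\hat t$. If $\hat t(ha)>\hat t(ha')$, then (\ref{eq:logb}) gives $\ln(b(ha)/b(ha'))\le-\Lambda\tau+4N\le-E$.

\smallskip\noindent\emph{Kind $\kS$.}
For a vector $r$ indexed by the player's nonempty sequences, write $r[\sigma]=\sum_{e\preceq\sigma}r(e)$. Define the compressed cost $\bar c(\sigma)=\sum_{ha\preceq\sigma}w(h)t(ha)$. By (\ref{eq:logb}), $|\ln x_b(\sigma)+\Lambda\bar c(\sigma)|\le2N^2$. Round the numbers $\bar c(\sigma)$ to $\hat c(\sigma)$. Since $\Lambda\tau=E+4N^2$,
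\begin{equation}\label{eq:order}
\hat c(\sigma)>\hat c(\sigma')\ \Longrightarrow\ x_b(\sigma)\le e^{-E}x_b(\sigma').
\end{equation}
Let $K$ be the cone defined by
\[
r\ge0,\qquad r(e)=0\ \text{ if }t(e)=0,\qquad r[\sigma]\le r[\sigma']\ \text{ if }\hat c(\sigma)\le\hat c(\sigma').
\]
Its coefficients are in $\{0,\pm1\}$. The vector $r(ha)=\hat c(ha)-\hat c(\pa(h))$ lies in $K$, because the rounding is monotone and $r[\sigma]=\hat c(\sigma)$. Also $|r(ha)-w(h)t(ha)|\le N\tau$. So $p(ha)=r(ha)/w(h)$ satisfies $\|p-t\|\le N\tau\gamma^{-N}=\rho/(2N)$.

Lemma~\ref{lem:decompress} now gives $p'$ with $\|p'-t\|\le\rho/N$, such that the vector $r'(ha)=\omega(h)p'(ha)$ lies in $K$. Take $\theta=t-p'$. The payoff of a pure strategy $s$ increases by the sum of $\omega(h)\theta(ha)$ over the sequences that it plays. By (\ref{eq:loss}), its new payoff is
\[
v(\emptyset)-\sum_{e\text{ played by }s}r'(e).
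\]
We have $r'\ge0$, and $r'$ vanishes on some action at every information set. The new cost of $\sigma$ is therefore exactly $r'[\sigma]$. If $r'[\sigma]>r'[\sigma']$, then $\hat c(\sigma)>\hat c(\sigma')$ by the definition of $K$, and (\ref{eq:order}) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
By Lemma~\ref{lem:lip} and Proposition~\ref{prop:ppad}, finding $z$ with $\|F^\kappa(z)-z\|\le1$ is in \PPAD. Output a vector $y\in[0,1]^d$ of multiples of $\rho/2$ with $\|y-y(b_z)\|\le\rho$. By Lemma~\ref{lem:backward} and (\ref{eq:E}), it is $\rho$-almost proper.

For hardness, encode a bimatrix game as an EFGPR. By compactness, a $\rho$-almost proper assessment is within $\rho$ of a Nash equilibrium of a game whose payoffs are within $\rho$. After normalization, it gives a profile at which no player can gain more than $O(N\rho)$. Finding such a profile is \PPAD-hard already for inverse polynomial $\rho$ \cite{CDT09}.
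\end{proof}

\section{Approximating a proper assessment is in \PPAD\ for almost every game}\label{sec:near}

We now show that ``almost'' implies ``near'' for typical payoffs. The tree, including its chance probabilities, is arbitrary.

\begin{theorem}\label{thm:near}
There is a constant $C$ with the following property. Let $T$ have $N$ nodes, and let $0<\rho\le\delta\le1$ with $1/\delta$ an integer. Let $u\in\R^m$ have independent random coordinates, each of which lies in any given closed interval of length $\rho$ with probability at most $\beta$. Then, with probability at least
\[
1-\beta\,N^{CN^2}\delta^{-2N},
\]
every $\rho$-almost proper assessment of $(T,u)$ is within $3\delta$ of a proper assessment of $(T,u)$ of the same kind.
\end{theorem}

Fix a kind. For a closed box $Q\subseteq\R^d$ and $\epsilon>0$, let $A(Q,\epsilon)$ be the set of payoff vectors $u'$ for which $(T,u')$ has an $\epsilon$-proper profile with assessment in $Q$. Let $A^+(Q,\epsilon)=A(Q,\epsilon)+[-\rho,\rho]^m$. The point of the next lemma is that its bound does not depend on $\epsilon$.

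\begin{lemma}\label{lem:tube}
$\Pr[u\in A^+(Q,\epsilon)\setminus A(Q,\epsilon)]\le\beta N^{O(N^2)}$.
\end{lemma}

\begin{proof}
Let $A_j=A(Q,\epsilon)+([-\rho,\rho]^j\times\{0\}^{m-j})$, so that $A_0=A(Q,\epsilon)$ and $A_m=A^+(Q,\epsilon)$. Consider a line parallel to the $j$-th axis. Its intersection with $A_{j-1}$ is the projection of a set defined by $N^{O(1)}$ polynomials of degree at most $N+1$ in $O(N^2)$ variables. By Proposition~\ref{prop:rag}(2), that intersection is a union of at most $D=N^{O(N^2)}$ intervals, some of which may be points.

On this line, $A_j$ is obtained by extending each interval by $\rho$ at both ends. So $A_j\setminus A_{j-1}$ is covered there by $2D$ closed intervals of length $\rho$. Conditioning on the other coordinates of $u$ gives $\Pr[u\in A_j\setminus A_{j-1}]\le2D\beta$. Now sum over $j\le m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
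Consider the closed balls $Q$ of radius $2\delta$ centered at the points of $\delta\mathbb Z^d\cap[0,1]^d$. There are at most $(2/\delta)^{2N}$ of them. Call $u$ \emph{bad for $Q$} if it belongs to $A^+(Q,1/l)$ for every positive integer $l$, but lies outside $A(Q,1/l)$ for some $l$. The sets $A(Q,1/l)$ decrease with $l$. The bad set is therefore the increasing union over $l$ of the sets
\[
\Big(\bigcap_{l'}A^+(Q,1/l')\Big)\setminus A(Q,1/l).
\]
Each of these has probability at most $\beta N^{O(N^2)}$ by Lemma~\ref{lem:tube}, and hence so does their union. By a union bound over balls and kinds, with the stated probability $u$ is bad for none of them.

Take such a $u$, and let $y$ be $\rho$-almost proper. Choose a ball $Q$ whose center is within $\delta$ of $y$. By (\ref{eq:almost}), $u\in A^+(Q,1/l)$ for every $l$. Hence $u\in A(Q,1/l)$ for every $l$. By compactness, $Q$ contains a proper assessment of $(T,u)$, and that assessment is within $3\delta$ of $y$.
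\end{proof}

\begin{corollary}\label{cor:smooth}
Consider the problem of computing a point within $2^{-k}$ of a proper assessment, of either kind, of an $n$-player EFGPR $(T,u)$.
\begin{enumerate}
\item There is a polynomial $P'$ and a deterministic polynomial time reduction to \textsc{End-of-Line} with the following property. For every $T$, $k$ and $B\ge P'(N+k)$, the reduction solves the problem for all but a $2^{-k}$ fraction of the vectors $u\in[0,1]^m$ whose entries are positive multiples of $2^{-B}$.
\item Suppose that the payoffs are independent random numbers in $[0,1]$ with densities at most $\phi$. Then the problem is solved with probability at least $1-2^{-k}$ by a reduction to \textsc{End-of-Line} whose running time is polynomial in the size of $T$, in $k$ and in $\log\phi$.
\item The problem in (2) is \PPAD-hard under randomized reductions.
\end{enumerate}
The same statements hold for sequential, perfect, quasi-perfect, quasi-proper, extensive form proper and normal form proper equilibrium.
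\end{corollary}

\begin{proof}
Put $\delta=2^{-k-2}$, and take $\phi=2$ in case (1). Choose a power of two $\rho\le\delta$ with $\phi\rho N^{CN^2}\delta^{-2N}\le2^{-k}$, such that $\log(1/\rho)$ is polynomial in $N$, $k$ and $\log\phi$. In both cases the hypothesis of Theorem~\ref{thm:near} holds with $\beta=\phi\rho$, provided that $2^{-B}\le\rho$ in case (1). Round the payoffs to multiples of $\rho/2$, and use Theorem~\ref{thm:almost} to compute a $(\rho/2)$-almost proper assessment of the rounded game. It is $\rho$-almost proper for $(T,u)$, so Theorem~\ref{thm:near} applies.

For (3), we argue as in \cite{CDT09}. Perturb the payoffs of a bimatrix game independently and uniformly by an inverse polynomial amount. A point close to an equilibrium of the perturbed game gives an approximate equilibrium of the original game. The final assertion follows from Proposition~\ref{prop:refine}.
\end{proof}

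There is also a consequence for \emph{every} game $G$. By perturbing $G$ at random and making one \PPAD\ query, we obtain a game $G'$ within $2^{-k}$ of $G$ and a point that, with probability $1-2^{-k}$, is within $2^{-k}$ of an exact proper assessment of $G'$.

\section{Approximating the value of a stochastic game is in \PPAD}\label{sec:stoch}

A \emph{stochastic game} has $n$ players, a finite set $S$ of states, and finite action sets. For each state $s$ and action profile $\mathbf a$, the input lists rational rewards $r_i(s,\mathbf a)\in[0,1]$ and rational transition probabilities $p(s'\mid s,\mathbf a)$. With discount rate $\lambda$, player $i$ receives the expectation of $\lambda\sum_{j\ge0}(1-\lambda)^jr_i(s_j,\mathbf a_j)$. A stationary profile is a \emph{$\delta$-equilibrium} if, from every initial state, no player can gain more than $\delta$ by any deviation. As before, we describe such a profile by a rational vector $z$, with player $i$ choosing $a$ at $s$ with probability proportional to $e^{-z_i(s,a)}$.

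A two-player game with $r_1+r_2=1$ is \emph{zero-sum}. It has a discounted value $v_\lambda(s)$, which is the unique solution of Shapley's equations \cite{Sh53}. The limit $v_0(s)=\lim_{\lambda\to0}v_\lambda(s)$ exists \cite{BK76}, and it is the value of the undiscounted, or limit average, game \cite{MN81}. A concurrent reachability game is the case where the reward is $1$ at an absorbing target and $0$ elsewhere.

\begin{theorem}\label{thm:disc}
Given an $n$-player stochastic game, $\delta=2^{-k}$, and a positive integer $E$ in binary, computing a stationary $\delta$-equilibrium for the discount rate $\lambda=2^{-E}$, together with its payoffs to within $\delta$, is in \PPAD.
\end{theorem}

\begin{theorem}\label{thm:value}
Given a zero-sum stochastic game and $\delta=2^{-k}$, approximating $v_0$ to within $\delta$ is in \PPAD. In particular, distinguishing $v_0(s)\ge\alpha+\delta$ from $v_0(s)\le\alpha-\delta$, for a given rational $\alpha$, is a promise problem in $\NP\cap\coNP$.
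\end{theorem}

Replace each reward $r$ by $1/4+r/2$, which halves all payoff differences. For each player $i$, add absorbing states $\bot$ and $\top$ and define
\[
P_i(\top\mid s,\mathbf a)=\lambda r_i(s,\mathbf a),\quad
P_i(\bot\mid s,\mathbf a)=\lambda(1-r_i(s,\mathbf a)),\quad
P_i(s'\mid s,\mathbf a)=(1-\lambda)p(s'\mid s,\mathbf a).
\]
His payoff is the probability of absorption at $\top$. Each absorbing state is entered with probability at least $\lambda/4$ at every step. Let $A$ bound the number of actions of a player, and put
\[
M=|S|+1,\qquad \eta=\frac1{2M},\qquad L=\frac{2(E+3)}{\eta},\qquad \rho=\frac{\delta}{48M},\qquad
\Lambda=\Big\lceil\frac{L+2+2A/\rho}{\rho}\Big\rceil.
\]
All of these have polynomially many bits. We usually omit the index $i$.

Each player has a vector of \emph{positions} $\xi\in[\eta,1-\eta]^S$, extended by $\xi(\bot)=0$ and $\xi(\top)=1$. Sorting the $M+1$ positions divides $[0,1]$ into $M$ gaps, of lengths $\Delta_1,\dots,\Delta_M$ from bottom to top. Let $\psi(\Delta)=e^{L\Delta}-1$, and define the \emph{height} of a state by
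\[
V(s)=\sum_{\text{gaps $j$ below $s$}}\psi(\Delta_j).
\]
Since $\psi(0)=0$, the order of tied states is irrelevant. The ratio $V(s)/V(\top)$ will be our estimate of the player's payoff. Define the expected rise and fall in height by
\[
\Up(s,\mathbf a)=\sum_{s'}P(s'\mid s,\mathbf a)\,(V(s')-V(s))_+,\qquad
\Dn(s,\mathbf a)=\sum_{s'}P(s'\mid s,\mathbf a)\,(V(s)-V(s'))_+,
\]
where the sums include $\bot$ and $\top$. The first and last gaps have length at least $\eta$, and $(\lambda/4)\psi(\eta)\ge1$. Also $\psi$ is superadditive, so $V(\top)\le\psi(1)$. Therefore
\begin{equation}\label{eq:range}
1\le\Up(s,\mathbf a),\ \Dn(s,\mathbf a)\le e^L.
\end{equation}

Let the entries of $z$ range over $[0,2\Lambda L]$. For an action $a$ of our player, let $\Up(s,a)$ and $\Dn(s,a)$ be the averages over the other players' actions under the profile given by $z$. Let $\Up(s)$ and $\Dn(s)$ be the averages over everyone's actions. These averages also satisfy (\ref{eq:range}). Put
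\[
f(s,a)=\ln\frac{\Up(s,a)}{\Dn(s,a)},\qquad f(s)=\ln\frac{\Up(s)}{\Dn(s)},\qquad f^*(s)=\max_af(s,a).
\]
The map $F$ acts on the variables of each player by
\[
z(s,a)\mapsto\Lambda\,(f^*(s)-f(s,a)),\qquad
\xi(s)\mapsto\max\{\eta,\min\{1-\eta,\ \xi(s)+f(s)\}\}.
\]
By (\ref{eq:range}), it sends its box to itself.

\begin{lemma}\label{lem:slip}
The map $F$ satisfies the hypotheses of Proposition~\ref{prop:ppad}.
\end{lemma}

\begin{proof}
The quantity $X=(V(s')-V(s))_+$ is continuous in $\xi$. On each region where the order of the positions is fixed, it is a sum of at most $M$ terms $\psi(\Delta_j)$. Since $\psi'=L(\psi+1)$, its derivative in any direction of norm $1$ is at most $2L(X+M)$ in absolute value. The corresponding derivative of $\Up(s,\mathbf a)$ is thus at most $2L(\Up(s,\mathbf a)+M)$. By (\ref{eq:range}), $\ln\Up(s,\mathbf a)$ is $2L(M+1)$-Lipschitz. The same holds for $\Dn$. The logarithm of the probability of an action profile is $2n$-Lipschitz in $z$. So $F$ has Lipschitz constant $O(\Lambda(LM+n))$.

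Each $\Up$ and $\Dn$ is a sum of polynomially many nonnegative products of probabilities and numbers $\psi(\Delta_j)=e^{L\Delta_j}(1-e^{-L\Delta_j})$. At a rational point, each factor is either $0$ or has a logarithm that can be computed to any given number of bits in polynomial time. We then add the terms as in Lemma~\ref{lem:lip}.
\end{proof}

\begin{lemma}\label{lem:balance}
If $\|F(z,\xi)-(z,\xi)\|\le\rho$, then for every player, state $s\in S$ and action $a$,
\[
\Up(s,a)\le e^{3\rho}\Dn(s,a)\qquad\text{and}\qquad\Up(s)\ge e^{-3\rho}\Dn(s).
\]
\end{lemma}

\begin{proof}
We first show that $|f(s)|\le\rho$. Suppose that $f(s)>\rho$. The update of $\xi(s)$ must then be truncated, so $\xi(s)\ge1-\eta-\rho\ge1-5\eta/4$. Thus $\Up(s)\le\psi(5\eta/4)\le e^{5L\eta/4}$. Some gap has length at least $1/M=2\eta$, and it must lie below $s$. Hence
\[
\Dn(s)\ge\frac\lambda4\psi(2\eta)\ge\frac\lambda8e^{2L\eta}>e^{5L\eta/4},
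\]
where the last step uses $L\eta=2(E+3)$. This gives $f(s)<0$, a contradiction. The case $f(s)<-\rho$ is symmetric.

Call $a$ \emph{poor} if $f(s,a)<f^*(s)-\rho$. A poor action has $z(s,a)\ge\Lambda\rho-1$, while a maximizing action has $z(s,a)\le1$. So the poor actions have total probability at most $Ae^{2-\Lambda\rho}$. By (\ref{eq:range}) and the choice of $\Lambda$, they contribute at most $Ae^{L+2-\Lambda\rho}\le\rho/2\le(\rho/2)\Dn(s)$ to $\Dn(s)$. Summing over the other actions gives
\[
\Up(s)\ge e^{f^*(s)-\rho}(1-\rho/2)\Dn(s)\ge e^{f^*(s)-2\rho}\Dn(s).
\]
Therefore $f^*(s)\le f(s)+2\rho\le3\rho$.
\end{proof}

Play lasts for about $1/\lambda$ steps, so a bound that accumulated these errors step by step would be useless. Instead we pay for them once per gap.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
By Lemma~\ref{lem:slip} and Proposition~\ref{prop:ppad}, finding a point as in Lemma~\ref{lem:balance} is in \PPAD. Fix such a point and a player. Define $V^+$ and $V^-$ in the same way as $V$, but with $\psi(\Delta_j)$ multiplied by $e^{3\rho j}$ and by $e^{-3\rho j}$ respectively.

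Suppose that $s$ lies between gaps $j$ and $j+1$. A rise from $s$ involves only gaps of index at least $j+1$, and a fall involves only gaps of index at most $j$. For any action $a$, the expected change in $V^-$ is therefore at most
\[
e^{-3\rho(j+1)}\Up(s,a)-e^{-3\rho j}\Dn(s,a)\le0.
\]
So $V^-$ is a supermartingale under every deviation of the player. Likewise, if he follows the profile, the expected change in $V^+$ is at least
\[
e^{3\rho(j+1)}\Up(s)-e^{3\rho j}\Dn(s)\ge0,
\]
so $V^+$ is a submartingale.

Absorption occurs with probability $1$, and $V^\pm(\bot)=0$. Hence, starting from $s$, every deviation earns at most $V^-(s)/V^-(\top)$, and the profile earns at least $V^+(s)/V^+(\top)$. Both ratios are within a factor $e^{3\rho M}=e^{\delta/16}$ of $V(s)/V(\top)\in[0,1]$, and so they are within $\delta/8$ of it. After undoing the rescaling of rewards, no deviation gains more than $\delta/2$. Moreover, $V(s)/V(\top)$ can be evaluated to polynomial precision, and it determines the payoff to within $\delta$.
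\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
Let $\Psi(\lambda)$ assert that $\|v_{\lambda'}-v_{\lambda''}\|>\delta/4$ for some $\lambda',\lambda''\in(0,\lambda]\cap(0,1)$. This is an existential formula of polynomial length, since a solution of Shapley's equations is witnessed by optimal mixed actions at each state. It is false for all small $\lambda$, because $v_\lambda$ converges. By Proposition~\ref{prop:rag}(1), it is false at $\lambda=2^{-E}$ for an explicit integer $E$ with polynomially many bits. For this $\lambda$ we have $\|v_\lambda-v_0\|\le\delta/4$.

The payoff of a $(\delta/4)$-equilibrium of a zero-sum game is within $\delta/4$ of its value. So Theorem~\ref{thm:disc}, applied with precision $\delta/4$, approximates $v_0$ to within $3\delta/4$. Any solution of the resulting \textsc{End-of-Line} instance certifies the answer to the gap problem, whichever answer it is.
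\end{proof}

\section{Conclusions}

For almost every EFGPR, with any number of players, approximating any of the standard tremble-based refinements reduces to finding a Nash equilibrium of a bimatrix game. Scarf-type path following on the maps $F^{\kA}$ and $F^{\kS}$ does this with numbers of polynomial length, although the paths may be exponentially long. The value of every zero-sum stochastic game can be approximated in the same way. We have not addressed exact computation. The following questions remain.

\begin{enumerate}
\item Theorem~\ref{thm:near} perturbs each player's payoff at each leaf independently. Does it extend to natural classes in which many leaves must share the same outcome?
\item The maps of Section~\ref{sec:stoch} make no use of the zero-sum structure. Is approximating the undiscounted value also in $\mathsf{PLS}$, and hence in $\PPAD\cap\mathsf{PLS}$?
\end{enumerate}

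\end{document}
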